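# Persistent attractors with non-empty interior in $\mathbb P^k(\mathbb C)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study attractors, that is, topologically transitive attracting sets, of holomorphic endomorphisms of $\mathbb P^k$. For $k\ge 9$, we give an open set of maps which all have a proper mixing attractor with non-empty interior. For every $k\ge2$, we then construct such attractors in codimension one and prove that their measure of maximal entropy is absolutely continuous.

## 1. Introduction

This article deals with the stability and the size of attractors. Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$. An open set $U$ with $f(\overline U)\subset U$ is a *trapping region*, and $\mathcal A=\bigcap_j f^j(U)$ is the associated *attracting set*. It is an *attractor* if $f$ is topologically transitive on it. We call an attractor *trivial* if it is a periodic orbit or the whole space. For the general theory, see [FW, Di, Ta1].

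Non-trivial attractors were constructed in [JW, FS, Ro], using maps with a special algebraic structure such as an invariant pencil of lines. The trapping region survives a perturbation, but attracting cycles may then appear in it and destroy transitivity. To our knowledge, two basic questions have remained open. Can a non-trivial attractor persist on an open set of maps? Can it have interior points, or even positive volume?

The closest results concern attracting sets and do not give transitivity. Daurat [Da] and Daurat–Taflin [DT] obtained open sets of maps with non-pluripolar attracting sets. Taflin [Ta2] obtained open sets of maps with attracting sets of non-empty interior. Our first result answers both questions positively.

**Theorem 1.1.** *Let $k\ge9$ and let $d$ be a large enough perfect square. There is a non-empty open set of endomorphisms of $\mathbb P^k$ of degree $d$, each of which has a topologically mixing attractor $\mathcal A\ne\mathbb P^k$ that is the closure of its interior. These attractors all contain a fixed neighbourhood of a line, and their basins do not meet the Fatou set.*

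We start from the idea of [Da, DT]. There, one considers maps $[f_\infty(z):w^d+\varepsilon R(z)]$ and chooses $R$ so as to control the preimages of a point which stay in the trapping region. We prescribe $R$ along the inverse branches of $f_\infty$. This is possible in large degree by means of a Bergman projection, in the spirit of Donaldson [Do].

This freedom is used twice. First, every point of a given open set gets a preimage in that set, which is the covering property of blenders [BoD, Du, Ta2]. Second, a twist as in Nash [Na] unfolds the critical points of $f_\infty$. After breaking the pencil, we obtain a cone field which expands volumes, as for the real attractors of Turaev–Shilnikov [TS].

We do not obtain persistence for $k\le8$. The second question, however, has a positive answer in every dimension.

**Theorem 1.2.** *Let $k\ge2$ and let $B_1\Subset B_2$ be concentric balls in $\mathbb C^k$. There is an endomorphism of $\mathbb P^k$ with a topologically mixing attractor $\mathcal A$ which is the closure of its interior and satisfies*
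$$\mathbb P^k\setminus B_2\subset\mathcal A\subset\mathbb P^k\setminus B_1 .$$

In particular, a proper attractor can fill an arbitrarily large proportion of the volume. These examples form an open set among the maps $[F(z):Q(z,w)]$, where $F$ is a fixed Lattès map. Our last result describes their ergodic properties.

**Theorem 1.3.** *The maps in Theorem 1.2 can be chosen so that the following holds. There is a unique measure of maximal entropy $\nu$ on $\mathcal A$. It has entropy $(k-1)\log d$, is mixing, has support $\mathcal A$, and is absolutely continuous with respect to the volume of $\mathbb P^k$. Almost every orbit in the basin of $\mathcal A$ equidistributes towards $\nu$. One Lyapunov exponent of $\nu$ is negative and the others equal $\frac12\log d$.*

The proof adapts the small topological degree argument of [DT]. In that paper, if fewer than $d^{k-1}$ preimages stay in the trapping region, the push-forward contracts potentials in the sup norm, up to an error term. We count only the preimages whose unstable directions are tangent, and we get a contraction on densities in $L^2$. Counting tangencies goes back to Tsujii [Ts], for uniformly hyperbolic solenoids. Our attractors meet the critical set, and we handle this with a weight.

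Section 2 fixes the notation and treats maps preserving a fibration. Theorem 1.1 is proved in Section 3, Theorem 1.2 in Section 4 and Theorem 1.3 in Section 5. The last two sections do not depend on Section 3.

## 2. Attracting sets near a linear subspace

Let $1\le s<k$ and $p=k-s$. We write points of $\mathbb P^k$ as $[z:w]$ with $z\in\mathbb C^{s+1}$ and $w\in\mathbb C^p$. Outside $\{z=0\}$, put $\pi[z:w]=[z]$. Each fibre $L_y=\pi^{-1}(y)$ is a vector space with the norm $\|[z:w]\|=|w|/|z|$. Set $U_r=\{\|x\|<r\}$.

A linear map $M:\mathbb C^{s+1}\to\mathbb C^p$ defines points $M_y=[z:Mz]\in L_y$. Every $x\in L_y$ equals $M_y$ for some $M$ with $\|M\|=\|x\|$.

If $U_r$ is a trapping region, then $\mathcal A$ is the set of points having a backward orbit in $\overline U_r$. Hence
$$V\subset U_r\ \text{ and }\ V\subset f(V)\quad\Longrightarrow\quad V\subset\mathcal A. \tag{2.1}$$
We will also use that $f$ is an open map.

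The next lemma is standard, compare [JW, FS]. Recall that the equilibrium measure of an endomorphism of $\mathbb P^s$ is mixing and is its unique measure of maximal entropy $s\log d$ [BrD].

**Lemma 2.1.** *Assume that $U_r$ is a trapping region, that $\pi\circ f=g\circ\pi$, and that $f$ is $\frac12$-Lipschitz on each $L_y\cap\overline U_r$. Assume that the equilibrium measure $m$ of $g$ is equivalent to the volume. Then $\mathcal A$ has a unique measure of maximal entropy $\nu$. It has entropy $s\log d$, is mixing and has support $\mathcal A$. Almost every point of the basin is generic for $\nu$. Moreover, $f^j_*\nu'\to\nu$ for every measure $\nu'$ on $\overline U_r$ with $\pi_*\nu'=m$.*

*Proof.* For a backward orbit $\hat y=(y_{-j})$ of $g$, the nested sets $f^j(L_{y_{-j}}\cap\overline U_r)$ shrink uniformly to a point $h(\hat y)$. The map $h$ is continuous and onto $\mathcal A$, and $\pi$ conjugates the natural extensions of $f|_{\mathcal A}$ and $g$. So $\nu=h_*\hat m$ has the first properties, where $\hat m$ is the lift of $m$. Two points in the same fibre have uniformly asymptotic orbits, which gives the last two. ∎

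## 3. Existence of persistent attractors

In this section $s=1$ and $U=U_{10}$. We put $D_t=\{|z_1/z_0|<t\,r_0\}\subset\mathbb P^1$, where $r_0>0$ will be given by Lemma 3.2.

### 3.1. A sufficient condition

A *graph* over a disc is a holomorphic section of $\pi$ with values in $\overline U$. If $\Gamma$ is a graph over $D_2$ and $\pi(x)\in D_2$, we denote by $d(x,\Gamma)$ the distance from $x$ to $\Gamma$ in the fibre of $x$.

**Proposition 3.1.** *Assume that $U$ is a trapping region. Let $V_0,V_1\subset U$ be non-empty open sets, and let $\Sigma\subset\overline U$ satisfy $\pi(\Sigma)\cup\pi(f(\Sigma))\subset D_1$. Suppose the following.*

*(A) $\|Df^j(x)\|\to\infty$ for every $x\in U$.*

*(B) There are five discs with disjoint closures such that the image of any graph over one of them contains a graph over $D_2$.*

*(C) If $x\in\Sigma$ and $\Gamma$ is a graph over $D_2$, then $f(\Gamma)$ contains a graph $\Gamma'$ over $D_2$ with $d(f(x),\Gamma')\le\frac12d(x,\Gamma)$.*

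*(D) $V_0\subset f(V_0\cap\Sigma)$ and $V_1\subset f(V_0)$.*

*(E) Every backward orbit in $\overline U$ which avoids $V_0\cup V_1$ eventually stays in $\Sigma$.*

*Then $\mathcal A$ contains $V_0\cup V_1$, is the closure of its interior, and is topologically mixing.*

*Proof.* The inclusion follows from (D) and (2.1). Let $O\subset U$ be a small ball with centre $a$.

We claim that, for all large $j$, $f^j(O)$ contains a graph over one of the five discs. Suppose this fails for infinitely many $j$. By Ahlfors' five islands theorem [Be], the meromorphic functions on a disc which map no subdomain biholomorphically onto any of the five discs form a normal family. Apply this to the restrictions of $\pi\circ f^j$ to affine discs in $O$. It shows that these maps $\pi\circ f^j$ are uniformly Lipschitz near $a$. Over a small disc, $\overline U$ is bounded in an affine chart, so Cauchy's estimate bounds $Df^j(a)$. This contradicts (A).

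By (B), $f^j(O)$ therefore contains a graph over $D_2$ for all $j\ge j_0$. Let $X$ be the set of points $x$ with $\operatorname{dist}(x,f^j(O))\to0$. It is forward invariant.

If $x$ has a backward orbit with $x_{-l}\in\Sigma$ for all $l\ge1$, then (C) gives $\operatorname{dist}(x,f^j(O))\le C2^{-l}$ for $j\ge j_0+l$. So $x\in X$. By (D), $X$ contains $V_0$ and $V_1$. By (E), $X$ contains $\mathcal A$.

Taking $O\subset V_0$ shows that the interior of $\mathcal A$ is dense in $\mathcal A$. Thus every non-empty relatively open subset of $\mathcal A$ contains a ball $O$, and $\mathcal A\subset X$ gives mixing. ∎

### 3.2. Polynomials of large degree

Let $d=n^2$. The symbol $\asymp$ means equality up to factors bounded independently of $d$.

For $y\in\mathbb P^1$, choose a unit representative $z$ and a unit vector $z^\perp$ orthogonal to it. The *chart at $y$* is $\zeta\mapsto z+\zeta z^\perp$, and we put $\tau=n\zeta$. A homogeneous polynomial of degree at most $d$ which is bounded by $1$ on the unit sphere is bounded by $e^{|\tau|^2/2}$ in this chart. So Cauchy's estimates in $\tau$ are uniform in $d$.

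The following construction, with roots on parallels, is in the spirit of [BEMO].

**Lemma 3.2.** *There are $r_0>0$ and, for $n$ large, a pair $F=(F_0,F_1)$ of homogeneous polynomials of degree $d$ with $|F(z)|\asymp|z|^d$ and the following properties. The map $g=[F_0:F_1]$ has $d$ univalent inverse branches on $D_4$, with derivatives $\asymp1/n$. The zeros of $F_1$ become dense in $\mathbb P^1$ as $n\to\infty$.*

*Proof.* Let $\Phi(t)=\frac d2\log(1+e^{2t})$, so that $\Phi''=2\Phi'(1-\Phi'/d)$. Cut $\mathbb R$ into consecutive intervals $I_1,\dots,I_{2n-1}$ on which $\Phi'$ increases by $n_j=\min(j,2n-j)$. Let $t_j$ be the barycentre of the measure $\Phi''dt$ on $I_j$.

On the bounded intervals, $\Phi''\asymp n_j^2$ and $|I_j|\asymp1/n_j$. On the two unbounded ones, $\Phi''$ has mass one and decays exponentially. Hence $\Phi''(t_j)\asymp n_j^2$ and $t_{j+1}-t_j\asymp1/n_j$. Moreover,
$$\sum_jn_j(t-t_j)^+=\Phi(t)+O(1).$$
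Indeed, $\Phi(t)=\int(t-u)^+\Phi''(u)\,du$, and only the interval containing $t$ contributes to the difference.

Define
$$F_0(1,\zeta)=\prod_j\big(1+(\zeta e^{-t_j})^{n_j}\big),\qquad F_1(1,\zeta)=\prod_j\big(1-(\zeta e^{-t_j})^{n_j}\big).$$
Let $t=\log|\zeta|$ and let $t_i$ be the barycentre nearest to $t$. For $j\ne i$ we have $n_j|t-t_j|\ge c\min(n_j,|j-i|)$. So the numbers $e^{-n_j|t-t_j|}$, $j\ne i$, are bounded away from $1$ and have bounded sum. Therefore
$$|F_0|\asymp e^{\Phi(t)}|1+\omega|,\qquad |F_1|\asymp e^{\Phi(t)}|1-\omega|,$$
where $\omega$ is whichever of $(\zeta e^{-t_i})^{\pm n_i}$ has modulus at most $1$. This gives $|F(z)|\asymp|z|^d$.

At a zero of $F_1$ on the $i$-th circle, $|\zeta\,(F_1/F_0)'|\asymp n_i$. Also $(1+|\zeta|^2)/|\zeta|=(2d/\Phi''(t_i))^{1/2}\asymp n/n_i$. So the spherical derivative of $g$ is $\asymp n$ at each of the $d$ zeros. Cauchy's estimates in $\tau$ and the inverse function theorem give $r_0$. Finally, the zeros are $O(1/n)$-dense by construction. ∎

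Let $h$ be a continuous function on $\mathbb C^2\setminus\{0\}$ which is homogeneous of degree $N\in\{d-1,d\}$, that is, $h(tz)=t^Nh(z)$ for $t\in\mathbb C^*$. Its Bergman projection is the polynomial
$$\Pi h(z)=(N+1)\int_{|z'|=1}h(z')\langle z,z'\rangle^N\,dz',$$
where $dz'$ is the invariant probability measure. In the chart at $y$, the value and the $\tau$-derivative of $\Pi h$ at $0$ are
$$J(h)=\Big(\int h\,d\varrho,\ \frac Nd\int h\,\bar\tau\,d\varrho\Big),\qquad d\varrho=\frac{N+1}{\pi}\,\frac{d\mathrm{Leb}(\zeta)}{(1+|\zeta|^2)^{N+2}}.$$

**Lemma 3.3.** *If $h$ is a polynomial in $\zeta$ of degree at most $d+1$, then $J(h)=(h(0),\partial_\tau h(0))$. If $h$ is any function with $|h|\le(1+|\tau|)^2(1+|\zeta|^2)^{d/2}$, then $|J(h)|\le C$, with $C$ independent of $d$.*

*Proof.* The measure $\varrho$ is radial, has mass one, and $\int|\zeta|^2d\varrho=1/N$. This gives the first assertion. The second holds because $\int(1+|\tau|)^3(1+|\zeta|^2)^{d/2}d\varrho$ is bounded. ∎

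Call a function $\alpha$ *slow* if it is homogeneous of degree $0$ or $-1$ and its Lipschitz norm on the unit sphere is bounded independently of $d$. Let $P$ be a polynomial of degree $d$, bounded on the unit sphere. Lemma 3.3 shows that
$$\Pi(\alpha P)\text{ and }\alpha(z)P\text{ have the same 1-jet in }\tau\text{ at }y=[z],\text{ up to }O(1/n). \tag{3.1}$$
We refer to this as *freezing* $\alpha$.

### 3.3. Construction of the examples

We fix a small $\varepsilon>0$ and take $d$ large afterwards. The constants in $O(\cdot)$ do not depend on $\varepsilon$ or $d$. Write
$$w=(w',w'',w''')\in\mathbb C^2\oplus(\mathbb C^3\otimes\mathbb C^2)\oplus\mathbb C^{k-9},$$
and view $w''$ as a triple of vectors $w''_a\in\mathbb C^2$.

**Step 1. Unfolding the critical points.** Put
$$\mathbf s(z)=\frac{(2\operatorname{Re}\bar z_0z_1,\ 2\operatorname{Im}\bar z_0z_1,\ |z_0|^2-|z_1|^2)}{|z|^2},\qquad \mathbf n(z)=\big(z_0^2-z_1^2,\ i(z_0^2+z_1^2),\ -2z_0z_1\big).$$
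For $|z|=1$, the vectors $\mathbf s,\mathbf n,\bar{\mathbf n}$ form an orthogonal basis of $\mathbb C^3$, with norms $1,\sqrt2,\sqrt2$. In the chart at $y$, $\partial_{\bar\zeta}\mathbf s(0)$ is $\mathbf n(z)$ times a number of modulus one.

Let $\psi_a=\exp(i\varepsilon n\,\mathbf s_a)$ for $a=1,2,3$. Let $\Delta=\operatorname{diag}(\psi_1,\psi_2,\psi_3)$ and $e=i\Delta\,\partial_\zeta\mathbf s$. Then $e,\Delta\mathbf s,\Delta\mathbf n$ is an orthogonal basis, and
$$\psi(\tau)=\psi(0)+\varepsilon\tau\,e+i\varepsilon\bar\tau\,\Delta\partial_{\bar\zeta}\mathbf s+O(\varepsilon^2|\tau|^2).$$
Define $G=\Pi(\psi\otimes F)$. By Lemma 3.3, at $y$ we have
$$G=\psi\otimes F+\mathcal R,\qquad \partial_\tau G=\psi\otimes\partial_\tau F+\varepsilon\,e\otimes F+\mathcal R. \tag{3.2}$$
Here $\mathcal R$ denotes any term of the form $\Delta\mathbf n\otimes O(\varepsilon)+O(\varepsilon^2)$. The point is that the first-order error is orthogonal to $e$.

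**Step 2. The maps.** Consider four linear forms in $w$:
$$u_0(z,w)=\frac{\langle w',(z_1^3,z_0^3)\rangle}{|z|^6},\qquad u_a(z,w)=\frac{\langle w''_a,z\rangle}{|z|^2}\quad(a=1,2,3).$$
Let $T$, $\phi$, $\theta$ be slow functions on $\mathbb P^1$, to be chosen in Step 5, with
$$T(y)\in SU(2),\qquad \phi(y)\in\operatorname{Hom}(\mathbb C^2,\mathbb C^p),\ \|\phi\|\le8,\qquad |\theta|\le1.$$
Put $Z=T(y)F(z)$ and $W=(T(y)G_a(z))_a$. Let $A_1Z=(0,Z_0)$ and $A_2Z=(-Z_1,0)$, and let $A_i$ act on each $W_a$. Define vectors of $\mathbb C^{k+1}$ by
$$\gamma=(Z;\,0,W,0),$$
$$\beta_1=(A_1Z;\,(Z_1,0),A_1W,0),\qquad \beta_2=(A_2Z;\,(0,-Z_0),A_2W,0),$$
$$\beta_3=(0;\,0,(\mathbf s_aW_a)_a,0),\qquad \beta_0=(0;\,0,(\mathbf n_aW_a)_a,0).$$
With the shear $S_M(z;w)=(z;w+Mz)$, set
$$H(z,w)=S_{\phi(y)}\Big(\gamma+\varepsilon^2\sum_{a=0}^3u_a(z,w)\beta_a\Big)+\varepsilon^5\theta(y)\frac{\bar z_0F_0(z)}{|z|^2}\,(0;w).$$

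This expression is affine in $w$. Its coefficients are sums of products of a slow function and a component of $F$ or $G$. Applying $\Pi$ to each coefficient gives a homogeneous polynomial map $f_0$ of degree $d$. By (3.1), we may compute the 1-jet of $f_0$ by freezing the slow functions, with an error tending to $0$ as $d\to\infty$. In particular, the constants below do not depend on $T,\phi,\theta$.

The map $f_0$ is holomorphic near $\overline U$. Endomorphisms are dense among polynomial maps of degree $d$. So it suffices to prove that *every* endomorphism $f$ close enough to $f_0$ satisfies (A)–(E). For such an $f$ and $x\in L_y\cap\overline U$, (3.2) gives
$$\|f(x)\|<\|\phi(y)\|+2,\qquad \operatorname{dist}\big(\pi f(x),\,T(y)g(y)\big)=O(\varepsilon^2). \tag{3.3}$$
Moreover, $f$ is $O(\varepsilon^2)$-Lipschitz on the fibres of $\overline U$. In particular, $U$ is a trapping region.

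**Step 3. Proof of (A).** Let $P_z:\mathbb C^{k+1}\to\mathbb C^6$ be the linear map
$$P_z(\dot z;\dot w)=\big(\dot z,\ u_0(z,\dot w),\dots,u_3(z,\dot w)\big).$$
For a 5-vector $\mathbf v$ tangent at $[z:w]$, with $|z|=1$, define the seminorm $\Omega(\mathbf v)=|\det P_z((z;w)\wedge\mathbf v)|$. In the coordinates $(\zeta,w)$, it equals $|(d\zeta\wedge u_0\wedge\dots\wedge u_3)(\mathbf v)|$.

We claim that, for some $c>0$,
$$\big|\det P_Z(\gamma\wedge\partial_\tau\gamma\wedge\beta_0\wedge\dots\wedge\beta_3)\big|\ge c\,\varepsilon. \tag{3.4}$$
A shear acts trivially on $\{z=0\}$ and on the quotient by this subspace, so it does not change the determinant. We apply the shear $w''\mapsto w''-\psi(y)\otimes z$ and use (3.2).

In the first three rows, the columns $\beta_0,\beta_3$ vanish. The columns $\gamma,\beta_1,\beta_2$ have there a determinant of modulus $(|Z_0|^6+|Z_1|^6)/|Z|^6\asymp1$.

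In the last three rows, let $\mathcal R'$ denote terms of the form $O(\varepsilon)\Delta\mathbf n+O(\varepsilon^2)$. The columns $\gamma,\beta_1,\beta_2$ are $\mathcal R'$, and the column $\partial_\tau\gamma$ is $\varepsilon e+\mathcal R'$. The columns $\beta_3,\beta_0$ are $\Delta\mathbf s+O(\varepsilon)$ and $\Delta\mathbf n+O(\varepsilon)$.

Subtract from $\partial_\tau\gamma$ the bounded combination of $\gamma,\beta_1,\beta_2$ which kills its first three entries. The matrix becomes block triangular. The second block has determinant $\pm\varepsilon\big(\det(e,\Delta\mathbf s,\Delta\mathbf n)+O(\varepsilon)\big)$, which proves (3.4).

Now write $S=S_{\phi(y)}$. In the coordinates $(\zeta,w)$ we have $f=S\gamma+O(\varepsilon^2)$ and
$$Df=n\big(S\partial_\tau\gamma+O(\varepsilon^2)\big)\,d\zeta+\varepsilon^2\Big(\sum_aS\beta_a\otimes u_a+O(\varepsilon^3)\Big).$$
Taking fifth exterior powers and using (3.4), we get, with new constants $c,C$,
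$$\Omega(Df\,\mathbf v)\ge n\varepsilon^8\big(c\,\varepsilon\,\Omega(\mathbf v)-C\varepsilon^3|\mathbf v|\big),\qquad |Df\,\mathbf v|\le Cn\varepsilon^8\big(\Omega(\mathbf v)+\varepsilon^3|\mathbf v|\big).$$

Let $c_1=c/(4C)$. For $\varepsilon$ small, the non-trivial cone $\{\Omega(\mathbf v)\ge c_1\varepsilon|\mathbf v|\}$ is thus invariant. On it, $\Omega(Df\,\mathbf v)\ge\frac c2n\varepsilon^9\,\Omega(\mathbf v)$, and this factor exceeds $2$ for $n$ large. Hence $\|Df^j\|^5\gtrsim2^j$ on $\overline U$, which is (A).

**Step 4. Transform of graphs.** Let $E$ be a component of $g^{-1}(D_4)$ containing a point where $T=\mathrm{Id}$. Its diameter is $O(1/n)$, so $T=\mathrm{Id}+o(1)$ on $E$.

Let $\Gamma$ be a graph over $E$, parametrized by $t=g(y)\in D_4$. By (3.3), $\pi\circ f|_\Gamma$ is $O(\varepsilon^2)$-close to the identity in this parameter. So it is injective on $D_3$ and its image covers $D_2$. Thus $f(\Gamma)$ contains a graph $\Gamma'$ over $D_2$.

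We will have $T=\mathrm{Id}$ outside $D_1$. Choose five discs outside $D_1$ with disjoint closures. For $n$ large, each contains such a component $E$. This gives (B).

Next, let $x\in L_y\cap\overline U$ satisfy
$$y\in D_1,\qquad T(y)=\mathrm{Id},\qquad \pi f(x)\in D_1. \tag{3.5}$$
By (3.3), $y$ lies in a component $E$ as above, and $E\subset D_2$. Let $\Gamma$ be a graph over $D_2$ and let $x'$ be its point over $y$. Then $f(x')$ lies on $\Gamma'$, over $D_{3/2}$, and
$$\operatorname{dist}(f(x),f(x'))\le C\varepsilon^2d(x,\Gamma).$$
Graphs over $D_2$ are uniformly Lipschitz over $D_{3/2}$. So (C) holds at every point satisfying (3.5).

**Step 5. Prescribing preimages.** Let $V_1=U_2$ and $V_0=U_6\cap\pi^{-1}(D_1)$.

Consider a point $y\in D_1$ with $g(y)\in\overline D_1$, and the differential of the frozen map $H$ at $(\tau,w)=(0,0)$, viewed as a map to $\mathbb P^k$. Its determinant is a polynomial of degree $p$ in $\theta(y)$. The leading coefficient has modulus at least $c\,\varepsilon^{5p}$, because $|\partial_\tau g|$, $|F_0|$ and $|z_0|$ are bounded below. So the determinant has modulus at least $c\,\varepsilon^{5p}$ for some value of $\theta(y)$ on the unit circle.

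With that value, the inverse function theorem gives $\delta>0$, depending only on $\varepsilon$, such that for $d$ large
$$f\big(\{|\tau|<1,\ |w|<1\}\big)\ \text{contains the ball of radius }\delta\text{ centred at }[H(z,0)]. \tag{3.6}$$

Cover $\overline V_1$ by finitely many balls of radius $\delta$ with centres in $\overline V_1$. Do the same for $\overline V_0$. Denote the centres by $x_i$, and call the index $i$ *inner* in the first case and *outer* in the second. Choose smooth functions $0\le\rho_i\le1$ with disjoint supports in $D_1$, each equal to $1$ on some disc. These data do not depend on $d$.

For $i$ outer, let $T_i=\mathrm{Id}$. For $i$ inner, choose $T_i\in SU(2)$ sending $[1:0]$ to $\pi(x_i)$. By Lemma 3.2, for $d$ large there is a point $y_i$ near the centre of the disc where $\rho_i=1$ such that $T_i\,g(y_i)=\pi(x_i)$. In both cases $g(y_i)\in\overline D_1$.

On the support of $\rho_i$, define
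$$T=\exp(\rho_i\log T_i),\qquad \phi=\rho_iM_i,\qquad \theta=\rho_i\theta_i,$$
where $\log T_i\in\mathfrak{su}(2)$ and $\log\mathrm{Id}=0$. Elsewhere, let $T=\mathrm{Id}$, $\phi=0$ and $\theta=0$.

We choose $M_i$ so that $[H(z,0)]=x_i$ at $y_i$. Since $|W|<2|Z|$, this is possible with $\|M_i\|\le\|x_i\|+2$. Hence $\|M_i\|\le4$ for $i$ inner and $\|M_i\|\le8$ for $i$ outer. We then choose $\theta_i$ so that (3.6) holds at $y_i$. The numbers $M_i,\theta_i$ depend on $d$ but are bounded, so $T,\phi,\theta$ are slow.

Let $\Sigma$ be the set of $x\in\overline U$ such that $\pi(x)$ and $\pi f(x)$ lie in $D_1$ and $\pi(x)$ lies in no inner support. Its points satisfy (3.5), so (C) holds. The polydiscs in (3.6) are contained in $V_0$ and lie over the supports of the corresponding $\rho_i$. This gives (D).

Finally, let $(x_{-j})$ be a backward orbit in $\overline U$ avoiding $V_0\cup V_1$. For $j\ge1$, the point $\pi(x_{-j})$ lies in one of the supports, since otherwise (3.3) would give $x_{-j+1}\in V_1$. In particular, it lies in $D_1$. For $j\ge2$, this support is not inner, since otherwise (3.3) would give $x_{-j+1}\in V_0$. So $x_{-j}\in\Sigma$ for $j\ge2$, which is (E).

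Proposition 3.1 now applies. By (A), the basin contains no point of the Fatou set. This proves Theorem 1.1. ∎

## 4. Attractors of codimension one

From now on $s=k-1$ and $p=1$. In the chart $w=1$, the complement of $U_t$ is the closed ball of radius $1/t$. So, for Theorem 1.2, it suffices to fix $1<r\le2$ and to obtain $\overline U_1\subset\mathcal A\subset U_r$.

### 4.1. Polynomials adapted to a Lattès map

Let $\sigma$ and $\wp$ be the Weierstrass functions of $\mathbb Z[i]$, and let $\Lambda=\mathbb Z[i]^s$. For $\xi\in\mathbb C^s$, let $\Theta(\xi)\in\mathbb C^{k}\setminus\{0\}$ be the vector of coefficients of the polynomial
$$t\mapsto\prod_j\sigma(\xi_j)^2\big(1+t\wp(\xi_j)\big).$$
The map $[\Theta]:\mathbb C^s\to\mathbb P^s$ is the quotient by $\Lambda$, the sign changes and the permutations. For $\lambda\in\Lambda$,
$$\Theta(\xi+\lambda)=e_\lambda(\xi)\Theta(\xi),\qquad e_\lambda(\xi)=\exp\big(2\pi\langle\xi,\lambda\rangle+\pi|\lambda|^2\big).$$
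In particular, $|\Theta(\xi)|\asymp e^{\pi|\xi|^2}$.

Say that a function has *weight* $N$ if it is invariant under sign changes and permutations, and is multiplied by $e_\lambda^N$ under translation by $\lambda$. An entire function of weight $N$ descends to a section of $\mathcal O(N)$. So it equals $P\circ\Theta$ for a homogeneous polynomial $P$ of degree $N$.

In particular, $\Theta(n\xi)=F(\Theta(\xi))$ for a polynomial map $F$ of degree $d=n^2$. It induces a Lattès map $g$ of $\mathbb P^s$, whose Lyapunov exponents equal $\log n$. The equilibrium measure $m$ of $g$ is the image of the Lebesgue measure on the cube $K=[0,1)^{2s}$. It does not depend on $n$.

**Lemma 4.1.** *Let $l\in\{0,1\}$. Let $\alpha$ be a continuous map from $\mathbb C^k\setminus\{0\}$ to linear forms on $\mathbb C^k$, homogeneous of degree $-l$. There are homogeneous polynomials $P_n$ of degree $N=n^2-l$ such that, uniformly as $n\to\infty$,*
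$$|P_n(z)-\alpha(z)F(z)|=o\big(|F(z)|\,|z|^{-l}\big).$$

*Proof.* The function $u(\xi)=\alpha(\Theta(\xi))\Theta(n\xi)$ has weight $N$. So does its Bargmann projection
$$h(\xi)=(2N)^s\int_{\mathbb C^s}u(\xi+v)\,e^{-2\pi N\langle v,\xi\rangle-2\pi N|v|^2}\,dv .$$
Integrating in the variable $\xi+v$ shows that $h$ is entire. Write $h=P_n\circ\Theta$.

If we replace $\alpha(\Theta(\xi+v))$ by $\alpha(\Theta(\xi))$, the mean value property gives $u(\xi)$. Hence, for $\xi\in K$,
$$|h(\xi)-u(\xi)|\le Ce^{\pi n^2|\xi|^2}N^s\int\big|\alpha(\Theta(\xi+v))-\alpha(\Theta(\xi))\big|\,e^{-\pi(n^2-2l)|v|^2+C|v|}\,dv .$$
As $\alpha\circ\Theta$ is bounded and continuous, the right-hand side is $o(|\Theta(n\xi)|)$. We conclude by homogeneity. ∎

### 4.2. Construction of the examples

Let $\mathbb B$ be the closed unit ball of linear forms on $\mathbb C^k$. For $y=[z]$ and $y'=[z']$, let $c(y,y')=|\langle z,z'\rangle|/(|z||z'|)$. Put $c_0=1/(2\sqrt k)$. We fix a small $\kappa>0$ and set $\eta=c_0\kappa/4$.

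**Lemma 4.2.** *There are a continuous map $\phi:\mathbb P^s\to\mathbb B$ and a finite family of balls in $\mathbb P^s$ with the following properties.*

*(a) For each $M\in\mathbb B$ and $y'\in\mathbb P^s$, there is a ball of the family on which $\|\phi-M\|\le\eta$ and $c(\cdot,y')\ge c_0$.*

*(b) The measure $\phi_*m$ gives mass at most $Ct^{2k}$ to every ball of radius $t\ge\eta$, where $C$ depends only on $k$.*

*Proof.* Let $\mathcal N$ be a maximal $\eta$-separated subset of $\mathbb B$. Using Vitali's covering theorem, choose finitely many small disjoint closed balls in $\mathbb P^s$, labelled by points of $\mathcal N$, such that:

- each label is used close to each of the $k$ coordinate points;
- the balls with a given label have total measure at most $2/\#\mathcal N$;
- the complement of all the balls has measure at most $1/\#\mathcal N$.

Let $\phi$ be equal to the label on each ball, and extend it continuously with values in $\mathbb B$. For every $y'$, some coordinate point $y$ satisfies $c(y,y')\ge2c_0$. This gives (a).

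We have $\#\mathcal N\asymp\eta^{-2k}$, and a ball of radius $t\ge\eta$ contains $O((t/\eta)^{2k})$ points of $\mathcal N$. This gives (b). ∎

By Lemma 4.1, there are polynomials $R$ and $A$, of degrees $d$ and $d-1$, which approximate $\phi([z])F(z)$ and $\langle F(z),z\rangle/|z|^2$. Put
$$Q_0(z,w)=R(z)+\kappa A(z)w .$$
We take $n$ large. We then consider all endomorphisms $f=[F(z):Q(z,w)]$ with $Q$ close enough to $Q_0$, for instance $Q=Q_0+\varepsilon w^d$ with $\varepsilon\neq0$ small.

For $x\in L_y$ with $\|x\|\le2r$, we have
$$\big\|f(x)-\phi(y)_{g(y)}-\kappa\,a_y(x)\big\|\le\kappa^2. \tag{4.1}$$
Here $a_y[z:w]=[F(z):\langle F(z),z\rangle|z|^{-2}w]$ is a linear map $L_y\to L_{g(y)}$ of norm $c(y,g(y))\le1$.

*Proof of Theorem 1.2.* For $\kappa$ small, (4.1) and Cauchy's estimate show that $U_r$ is a trapping region and that $f$ is $\frac12$-Lipschitz on its fibres. By Lemma 2.1, $\mathcal A$ is the support of a mixing measure. So it is topologically mixing.

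Let $x'\in\overline U_1\cap L_{y'}$ and write $x'=M_{y'}$ with $M\in\mathbb B$. For $n$ large, every fibre of $g$ meets every ball of the family in Lemma 4.2. So there is $y\in g^{-1}(y')$ with $\|\phi(y)-M\|\le\eta$ and $c(y,y')\ge c_0$.

On the circle $\|x\|=1/2$ of $L_y$,
$$\|f(x)-x'-\kappa a_y(x)\|\le\eta+\kappa^2<2\eta\le\|\kappa a_y(x)\| .$$
By Rouché's theorem, $x'$ has a preimage in $U_{1/2}$. Thus $\overline U_1\subset\mathcal A$ by (2.1). The open sets $f^j(U_1)$ lie in $\mathcal A$, and their union is dense in $\mathcal A$ by transitivity. ∎

## 5. Absolute continuity

We keep the maps of Section 4. Lemma 2.1 gives all the assertions of Theorem 1.3 except those on the exponents and on absolute continuity. Since $f$ preserves the fibration, its exponents are those of $g$ together with the exponent along the fibres. The latter is at most $-\log2$. It remains to prove that $\nu$ is absolutely continuous when $\kappa$ is small.

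### 5.1. A counting criterion

Let $B=(-1,2)^{2s}$. In what follows, $\lambda$ runs over the $d^s$ points of $\{0,\dots,n-1\}^{2s}\subset\Lambda$. Put
$$\xi_\lambda=\frac{\xi+\lambda}{n},\qquad q_\lambda(\xi,w)=e_\lambda(\xi)^{-1}Q(\Theta(\xi_\lambda),w).$$
The map $\Psi(\xi,w)=[\Theta(\xi):w]$ semi-conjugates to $f$ the map
$$\tilde f(\xi_\lambda,w)=(\xi,q_\lambda(\xi,w)),\qquad \xi\in K,$$
which acts on $V=\{(\xi,w):\xi\in K,\ |w|\le r|\Theta(\xi)|\}$.

A holomorphic function $S$ on $B$ is *admissible* if $|S|\le r|\Theta|$. Then $\mathcal T_\lambda S(\xi)=q_\lambda(\xi,S(\xi_\lambda))$ is admissible too. Let $m_S$ be the lift of the Lebesgue measure on $K$ to the graph of $S$. We have
$$\tilde f_*m_S=d^{-s}\sum_\lambda m_{\mathcal T_\lambda S}.$$
Define
$$\chi=\inf_{S\text{ admissible}}\ d^{-s}\sum_\lambda\int_K\log\big|\partial_wq_\lambda(\xi,S(\xi_\lambda))\big|\,d\xi .$$

We say that $\lambda$ and $\lambda'$ are *tangent at $\xi$* if $|\nabla\mathcal T_\lambda S(\xi)-\nabla\mathcal T_{\lambda'}S'(\xi)|\le\kappa$ for some admissible $S,S'$. This relation is reflexive and symmetric.

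**Proposition 5.1.** *Let $N:K\to[1,\infty)$ be a bounded Borel function. Assume that, for every $(\xi,w)\in V$ and every $\lambda$, the point $(\xi,w)$ has at most $N(\xi)$ preimages $(\xi_{\lambda'},w')\in V$ with $\lambda'$ tangent to $\lambda$ at $\xi$. If*
$$\int_K\log N<\log d^s+2\chi,$$
*then $\nu$ is absolutely continuous.*

*Proof.* Choose $0<\theta<1$ such that $c=\chi+\frac12\big(\log(\theta d^s)-\int_K\log N\big)>0$. Define on $V$ the function
$$b(\xi_\lambda,w)=|\partial_wq_\lambda(\xi,w)|\,\big(\theta d^s/N(\xi)\big)^{1/2}.$$
We have $\log b\le L$ for some $L>0$, and $\int\log b\,dm_S\ge c$ for every admissible $S$.

Let $\nu_0$ be the average of $m_S$ over the constant functions $S$ with value in a small disc. It has a bounded density. The measures $\nu_j=\tilde f^j_*\nu_0$ are absolutely continuous. Each has the form $\int m_S\,dP_j(S)$ for a probability measure $P_j$.

Define weights on $V$ by
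$$\omega_0=1,\qquad \omega_{j+1}=\min\big(1,\ \omega_j\cdot b\circ\tilde f^j\big).$$
Let $\varphi_j$ be the density of $\tilde f^j_*(\omega_j\nu_0)$. We show that these densities keep a definite mass along a subsequence and are bounded in $L^2$.

*Mass.* This is a form of Pliss' lemma. Considering separately the cases $\omega_{j+1}<1$ and $\omega_{j+1}=1$, we get
$$\log b\circ\tilde f^j\le\log\omega_{j+1}-\log\omega_j+L\,\omega_{j+1}.$$
Sum over $j<J$ and integrate against $\nu_0$. This gives $Jc\le L\sum_{j=1}^J\int\varphi_j$. Hence $\limsup\int\varphi_j\ge c/L$.

*Bound in $L^2$.* Write $\varphi_{j+1}=\sum_\lambda\varphi^\lambda$ according to the branch used at the last step. The real Jacobian of $\tilde f$ is $d^s|\partial_wq_\lambda|^2$. Since $\omega_{j+1}\le\omega_j\cdot b\circ\tilde f^j$,
$$\varphi^\lambda(\xi,w)\le\Big(\frac{\theta}{d^sN(\xi)}\Big)^{1/2}\sum_{w':\,q_\lambda(\xi,w')=w}\frac{\varphi_j(\xi_\lambda,w')}{|\partial_wq_\lambda(\xi,w')|}.$$

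Index the preimages of $(\xi,w)$ in $V$ by $i$, and denote the corresponding quotients by $t_i$. Each preimage is tangent to at most $N(\xi)$ preimages. Using $2t_it_{i'}\le t_i^2+t_{i'}^2$, we get
$$\sum_{\lambda,\lambda'\text{ tangent at }\xi}\varphi^\lambda\varphi^{\lambda'}\le\theta d^{-s}\sum_it_i^2 .$$
By change of variables, the integral of the right-hand side equals $\theta\|\varphi_j\|_2^2$.

For the other pairs we use $\omega_{j+1}\le1$. It shows that the measure with density $\varphi^\lambda$ is at most $d^{-s}\int m_{\mathcal T_\lambda S}\,dP_j$. Let $E$ be the set of $\xi\in K$ at which $\lambda,\lambda'$ are not tangent. Lebesgue's differentiation theorem in $w$ and Fatou's lemma give
$$\int_{E\times\mathbb C}\varphi^\lambda\varphi^{\lambda'}\le d^{-2s}\liminf_{t\to0}\frac1{\pi t^2}\sup_u\ \mathrm{Leb}\{\xi\in K:\ |u(\xi)|<t,\ |\nabla u(\xi)|>\kappa\},$$
where $u$ runs over the differences of two admissible functions.

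The last measure is $O(t^2)$, uniformly in $u$. Indeed, the second derivatives of $u$ are uniformly bounded near $\overline K$. Cover $K$ by a fixed number of small polydiscs. If one of them contains a point where $|\nabla u|>\kappa$, then some partial derivative of $u$ is nearly constant on it and bounded below. In that direction, the slices of $\{|u|<t\}$ have diameter $O(t)$, and Fubini's theorem applies.

Summing over all pairs, we obtain
$$\|\varphi_{j+1}\|_2^2\le\theta\|\varphi_j\|_2^2+C.$$

*Conclusion.* A subsequence of $(\varphi_j)$ converges weakly in $L^2$ to a function $\varphi\ge0$ with $\int\varphi\ge c/L$. By Lemma 2.1, $\Psi_*\nu_j\to\nu$. So $\Psi_*(\varphi\,\mathrm{Leb})\le\nu$, and the absolutely continuous part $\nu_{ac}$ of $\nu$ is non-zero.

Since $f$ sends absolutely continuous measures to absolutely continuous measures, $f_*\nu_{ac}\le\nu_{ac}$. The two measures have the same mass, so they are equal. By ergodicity, $\nu=\nu_{ac}$. ∎

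### 5.2. Proof of Theorem 1.3

The constants $C_i$ below, and those in $O(\cdot)$, do not depend on $\kappa$, $\phi$ or $n$. Put
$$M_\lambda=\phi([\Theta(\lambda/n)]),\qquad a_\lambda(\xi)=\frac{\langle\Theta(\xi),\Theta(\lambda/n)\rangle}{|\Theta(\lambda/n)|^2}.$$
For $n$ large, (4.1) reads
$$q_\lambda(\xi,w)=M_\lambda\Theta(\xi)+\kappa\,a_\lambda(\xi)\,w+O(\kappa^2)\qquad(\xi\in B,\ |w|\le2r|\Theta(\xi_\lambda)|). \tag{5.1}$$

We first bound $\chi$. For $S$ admissible, the holomorphic function $\kappa^{-1}\partial_wq_\lambda(\xi,S(\xi_\lambda))$ equals $a_\lambda+O(\kappa)$. It is uniformly bounded on $B$ and has modulus at least $1/2$ at $\lambda/n\in K$. By compactness of plurisubharmonic functions, the integral over $K$ of the logarithm of its modulus is at least $-C_1$. Hence
$$\chi\ge\log\kappa-C_1. \tag{5.2}$$

We now count preimages. Fix a compact set $K_0\subset K$ of measure at least $3/4$ which avoids the ramification of $[\Theta]$. For $\xi\in K_0$, the vectors $\Theta,\partial_1\Theta,\dots,\partial_s\Theta$ form a basis of $\mathbb C^k$, with uniformly bounded dual basis.

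Let $\xi\in K_0$. Suppose that $(\xi_{\lambda'},w')\in V$ is a preimage of $(\xi,w)$ and that $\lambda'$ is tangent to $\lambda$ at $\xi$. By (5.1) and Cauchy's estimate,
$$M_{\lambda'}\Theta(\xi)=w+O(\kappa),\qquad M_{\lambda'}\nabla\Theta(\xi)=M_\lambda\nabla\Theta(\xi)+O(\kappa).$$
So $M_{\lambda'}$ lies in a ball of radius $C_2\kappa$ determined by $\xi$, $w$ and $\lambda$.

For $n$ large, $\phi\circ[\Theta]$ differs from $M_{\lambda'}$ by less than $\kappa$ on the cube $(K+\lambda')/n$, which has measure $d^{-s}$. By Lemma 4.2(b), there are at most $C_3\kappa^{2k}d^s$ such indices $\lambda'$.

Each index gives at most $d$ preimages, since $q_{\lambda'}(\xi,\cdot)$ is a polynomial of degree $d$. For $Q=Q_0$ this polynomial is affine, and its slope is a non-zero holomorphic function of $\xi$. So, for $Q$ close to $Q_0$, all the maps $q_{\lambda'}(\xi,\cdot)$ are injective on the relevant discs when $\xi$ is outside a set $K_1$ of measure at most $1/\log d$.

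We may therefore take $N=C_3\kappa^{2k}d^s$ on $K_0$ and $N=d^s$ elsewhere, multiplied by $d$ on $K_1$. This function is at least $1$ for $n$ large. As $\frac34\cdot2k\ge3$,
$$\int_K\log N\le\log d^s+3\log\kappa+C_4 .$$
By (5.2), this is smaller than $\log d^s+2\chi$ when $\kappa$ is small. Proposition 5.1 completes the proof. ∎
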